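\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lat}{\mathbb L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\sd}{\mathbin\triangle}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\artanh}{artanh}
\title[Fractal domain walls]{Fractal domain walls in the planar Edwards--Anderson spin glass}
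\author{Claude}
\date{Autonomous unpublished manuscript}
\setlist{itemsep=3pt,topsep=5pt}
\begin{document}
\begin{abstract}
Passing from periodic to antiperiodic boundary conditions inserts one domain wall into the ground state of the two-dimensional Edwards--Anderson spin glass. This wall has been predicted since the 1980s to be a fractal curve. We prove the prediction for Gaussian couplings: in a system of side $L$, the wall has length between $L^{1+\varepsilon}$ and $L^{2-\varepsilon}$ with high probability. Corresponding bounds hold at every resolution, so all subsequential scaling limits have box dimensions strictly between one and two. We also obtain a polynomial upper bound on the tail of the diameter of a critical droplet. The proof rests on an exact identity. For two-sided exponential couplings on any planar graph, the wall has the law of a branch of the minimal spanning arborescence of the dual graph. We then prove a Harnack inequality and a circuit estimate for the loop contracting random walk. Both are uniform under edge subdivision and therefore pass to Gaussian couplings.
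\end{abstract}
\maketitle

\section{Introduction}

A domain wall is the interface between two ground states of a spin system with the same couplings and different boundary conditions. In a ferromagnet with couplings bounded above and below, the wall across a square has length comparable to the side. We prove that in the planar Edwards--Anderson spin glass \cite{EA} it is longer than the side by a power, and shorter than the area by a power. The same is true after coarse graining at any scale.

In the usual notation $L^{d_s}$ for the length of a wall, the result is $1<d_s<2$. Fractal walls are a basic assumption of the scaling theory of Fisher and Huse \cite{FH} and Bray and Moore \cite{BM}. In two dimensions the exponent has been measured repeatedly \cite{BM,MH,KW}, with the estimate $d_s=1.27319(9)$ in \cite{KW}. To our knowledge, neither of the trivial bounds $1\le d_s\le2$ had been improved rigorously. We do not determine $d_s$, and all statements concern zero temperature.

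\subsection{The wall and its dimension}

For $L\ge3$, place spins $\sigma_i\in\{-1,1\}$ on the cylinder $(\Z/L\Z)\times\{0,\ldots,L\}$, with free top and bottom rows. The Hamiltonian is
\[
 H(\sigma)=-\sum_{e=ij}J_e\sigma_i\sigma_j,
\]
summed over nearest-neighbor bonds. The couplings are independent. They are either all standard Gaussian or all \emph{Laplace}, that is, with density $\frac12e^{-|t|}$. The antiperiodic Hamiltonian is obtained by reversing the signs of the couplings between columns $L-1$ and $0$. Almost surely, each Hamiltonian has a unique ground state up to a global flip.

The \emph{domain wall} $\Gamma_L$ is the set of bonds that are satisfied in exactly one of the two ground states. Its dual edges form a simple path from the bottom of the cylinder to the top. The positive constants $c,C,\varepsilon$ in the next three theorems are absolute.

\begin{theorem}[Length of the wall]\label{thm:length}
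For every $L$,
\[
 cL^{1+\varepsilon}\le\E|\Gamma_L|\le CL^{2-\varepsilon},
 \qquad
 \Prob\bigl(L^{1+\varepsilon}\le|\Gamma_L|\le L^{2-\varepsilon}\bigr)\ge1-CL^{-\varepsilon}.
\]
\end{theorem}

Identify bonds with their midpoints. Let $\cN_s(\Gamma_L)$ be the least number of discs of radius $s$ in the flat cylinder that cover $\Gamma_L$.

\begin{theorem}[Covering numbers]\label{thm:cover}
For $1\le s\le L$,
\begin{align}
 \Prob\bigl(\cN_s(\Gamma_L)<c(L/s)^{1+\varepsilon}\bigr)&\le Ce^{-c\sqrt{L/s}},\label{eq:lower}\\
 \E\,\cN_s(\Gamma_L)&\le C(L/s)^{2-\varepsilon}.\label{eq:upper}
\end{align}
Every subsequential limit in law of $L^{-1}\Gamma_L$, for the Hausdorff metric, almost surely has lower and upper box dimensions in $[1+\varepsilon,2-\varepsilon]$.
\end{theorem}

The method also controls the response to a single coupling. Consider the box $\{0,\ldots,L\}^2$ with free boundary conditions, or with any deterministic boundary spins. For an interior bond $e=ij$, minimize $H$ once subject to $\sigma_i\sigma_j=1$ and once subject to $\sigma_i\sigma_j=-1$. The \emph{critical droplet} $\mathcal D(e)$ is the set of sites where the minimizers differ. With free boundary conditions we take the smaller of the two complementary choices.

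\begin{theorem}[Critical droplets]\label{thm:droplet}
If $e$ is at distance at least $r\ge1$ from the boundary, then
\[
 \Prob(\diam\mathcal D(e)\ge r)\le Cr^{-\varepsilon}.
\]
The average of $\E|\mathcal D(e)|$ over the interior bonds is at most $CL^{2-\varepsilon}$.
\end{theorem}

\subsection{An exact law for the wall}\label{sec:introexact}

Let $G=(V,E)$ be a finite connected multigraph without loops, with independent continuously distributed weights $J_e$. For $F\subseteq E$, let $\odd(F)$ be the set of vertices of odd degree in $F$. For $U\subseteq V$ of even size, let $F_U$ minimize $\sum_{e\in F}J_e$ subject to $\odd(F)=U$. For distinct $u,v\in V$, put
\begin{equation}\label{eq:wall}
 \Gamma(u,v)=F_\varnothing\sd F_{\{u,v\}}.
\end{equation}
Almost surely this set contains no cycle, because switching a cycle would improve one of the two minimizers. It is therefore a simple path from $u$ to $v$.

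On a planar graph, the sets $\{ij:\sigma_i\sigma_j=-1\}$ are exactly the dual edge sets $F$ with $\odd(F)=\varnothing$, and $H=2\sum_{e\in F}J_e-\sum_eJ_e$. Reversing the couplings along a dual path from $u$ to $v$ replaces the constraint by $\odd(F)=\{u,v\}$. Thus $\Gamma_L=\Gamma(u,v)$, where $G$ is the dual of the cylinder and $u,v$ are its two end faces. This is the classical reduction of planar ground states to a matching problem \cite{BMRU}.

Now give each \emph{oriented} edge of $G$ an independent exponential weight of mean one. The minimal spanning arborescence rooted at $v$ is the spanning tree, oriented towards $v$, of least total weight. Let $\gamma(u,v)$ be its branch from $u$ to $v$.

\begin{theorem}[Walls are branches]\label{thm:exact}
For independent Laplace weights on any finite connected multigraph without loops, $\Gamma(u,v)$ and $\gamma(u,v)$ have the same law.
\end{theorem}

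Subdividing an edge of $G$ into $n$ edges replaces its weight by a sum of $n$ Laplace variables. Estimates for branches that are uniform in $n$ therefore apply to Gaussian walls.

\subsection{Circuits as obstacles}

The arborescence is built by repeatedly contracting directed cycles, and this construction is local. A branch visits each contracted set in a single interval of time. If a contracted set surrounds a region, a branch with both ends outside cannot enter that region. We show that such a set appears in every annulus of fixed shape with probability bounded below, independently for disjoint annuli. These obstacles make the wall porous and force it to bend at every scale.

We use no correlation inequality and no comparison with simple random walk. The circuit estimate comes from lattice symmetry and the coalescence of explorations. The main step is to show that an exploration cannot avoid the symmetry lines through its starting point with probability close to one.

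The contraction algorithm is due to Chu and Liu \cite{CL} and Edmonds \cite{Ed}. Ray and Sen \cite{RS} introduced its random version, the loop contracting random walk, and developed the analogy with Wilson's algorithm \cite{Wi}. The blossoms of Section~\ref{sec:exact} are a form of the odd-cut duality of Edmonds and Johnson \cite{EJ}, and their description by level sets follows Seb\H{o} \cite{Se}. The substitution that proves Theorem~\ref{thm:exact} is a formal version of the rotation relating equations of special Lagrangian and Monge--Amp\`ere type; see \cite{Wa}. Forced planar intersections were used against directional behavior of random walks by Zerner and Merkl \cite{ZM}. The passage from obstacles at all scales to dimension greater than one is the method of Aizenman and Burchard \cite{AB}, applied to random spanning trees in \cite{ABNW}. We prove the version needed here.

The closest rigorous work on the geometry of spin glass interfaces is that of Chatterjee \cite{Ch}. He shows that the set of spins reversed by a small perturbation of all couplings has a boundary of size at least $L^{d-1/2}$, up to logarithms, when the perturbation is of size at least $1/L$. That set need not be connected, so the estimate does not bound the length of one wall. He also proves a lower bound of order $L$ on the mean volume of a critical droplet, which Theorem~\ref{thm:droplet} complements. Newman and Stein \cite{NS25} exclude critical droplets with boundaries of positive density in every dimension. Interfaces between infinite-volume planar ground states are studied in \cite{NS01,ADNS}. Basu Roy Chowdhury and Ganguly \cite{BG} use barriers at the lattice scale to gain a constant factor in the size of the Fourier spectral sample of a relative spin.

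Section~\ref{sec:walk} describes the contraction process. Section~\ref{sec:exact} proves Theorem~\ref{thm:exact}, and Section~\ref{sec:circuits} proves the circuit estimate. These two sections are independent of each other. Section~\ref{sec:dimension} deduces Theorems~\ref{thm:length}--\ref{thm:droplet}, and Section~\ref{sec:scope} discusses what remains open.

\section{Clusters and the loop contracting walk}\label{sec:walk}

Let $G=(V,E)$ be connected and locally finite, without loops. For a finite nonempty $B\subsetneq V$, let $\delta(B)$ be the set of edges leaving $B$, oriented outwards. Choose an \emph{arrow} $\xi(B)$ uniformly from $\delta(B)$, independently for all such $B$.

Fix a finite set $D\subseteq V$ and partition it into singletons. Whenever distinct blocks $B_1,\ldots,B_k$, $k\ge2$, are such that $\xi(B_i)$ ends in $B_{i+1}$ cyclically, replace them by their union and call them its children. Continue until no such cycle remains. Each block has one arrow, so distinct cycles are disjoint, and contracting one leaves the others intact. By induction on the number of blocks, neither the final partition nor the family of all blocks that appear depends on the order of contractions.

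We call the members of this family the \emph{clusters of $D$}. They are connected, and they are determined by the arrows of subsets of $D$. If $D\subseteq D'$, every cluster of $D$ is a cluster of $D'$, since we may contract inside $D$ first.

For $u,v$ in a cluster $B$, define a path $\gamma_B(u,v)$ recursively. It is trivial if $B$ is a singleton. If $u,v$ lie in the same child, use the path in that child. Otherwise follow the arrows from the child containing $u$ to the child containing $v$. Inside each child visited, use the recursively defined path from the point of entry, or $u$, to the point of exit, or $v$.

If $G$ is finite, the final partition of $V$ is $\{V\}$. The path $\gamma_V(u,v)$ is then the branch produced by the Chu--Liu--Edmonds algorithm. Indeed, that algorithm lets each block select its outgoing edge of least reduced weight, and exponential weights make these selections independent and uniform \cite[Section~3.5]{RS}. From now on we take $\gamma(u,v)=\gamma_V(u,v)$ as the definition.

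\begin{lemma}[Single visits]\label{lem:single}
For every cluster $B$ of $V$, the vertices of $\gamma(u,v)$ that lie in $B$ are consecutive along the path.
\end{lemma}
\begin{proof}
The intersection of a path $\gamma_{B'}(\cdot,\cdot)$ with a child $B''$ of $B'$ is empty or is a subpath of the form $\gamma_{B''}(\cdot,\cdot)$. Apply this along the chain of clusters from $V$ down to $B$.
\end{proof}

Suppose $D\ne V$ and $z\in D$. The \emph{walk from $z$ in $D$} maintains a list of disjoint clusters $B_0,\ldots,B_k$, initially just $\{z\}$, with $\xi(B_i)$ ending in $B_{i+1}$ for $i<k$. At each step it reads $\xi(B_k)$. If this arrow ends at a new vertex of $D$, that singleton is appended. If it ends in $B_i$, the blocks $B_i,\ldots,B_k$ are merged. If it leaves $D$, the walk stops. No arrow is read twice, so each step is uniform given the past. This is the loop contracting random walk of \cite{RS}.

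Let $R_z^D$ be the connected set of visited vertices, and let $X_z^D$ be the exit edge. The initial vertex of $X_z^D$ is called the \emph{last vertex} of the walk. For $a\in D$, start at the block of the final partition of $D$ that contains $a$, and follow arrows until they leave $D$. Let $T^D(a)$ be the union of the blocks encountered. It is connected.

\begin{lemma}[Coalescence and locality]\label{lem:walk}
The walks have the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $z\in D_0\subseteq D$, then $R_z^{D_0}\subseteq R_z^D$.
\item The sets $T^D(a)$, $a\in R_z^D$, are determined by the walk from $z$. They are nested, lie in $R_z^D$, and contain its last vertex. If $R_z^D\cap R_{z'}^D\ne\varnothing$, then $X_z^D=X_{z'}^D$.
\item Condition on the walk from $z'$ in $D$, and let $A$ be its range. The walk from $z$ in $D_0\subseteq D$, stopped at its first visit to $A$, has the same law as without conditioning.
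\end{enumerate}
\end{lemma}
\begin{proof}
The walk in $D_0$ is an initial part of the walk in $D$, which gives (i). When a walk stops, the arrows of its blocks lead out of $D$. These blocks can never lie on a cycle, so they belong to the final partition. This gives (ii). In (iii), the conditioning involves only arrows of subsets of $A$, and the stopped walk reads only arrows of sets disjoint from $A$.
\end{proof}

\section{The law of the wall}\label{sec:exact}

In this section $G$ is finite. We write both laws in Theorem~\ref{thm:exact} as sums over nested decompositions of $V$, and then compare the generating functions.

A \emph{cluster decomposition} of a singleton is trivial. A cluster decomposition of a larger set $B$ consists of a partition into at least two children, oriented edges forming one directed cycle through the children, and a cluster decomposition of each child. We write $B'\in\cH$ if the set $B'$ occurs in the decomposition $\cH$, including $B$ itself. Each $\cH$ defines paths $\gamma_\cH(u,v)$ as in Section~\ref{sec:walk}. For real parameters $(\zeta_e)$, put $\zeta^F=\prod_{e\in F}\zeta_e$. Since the arrows are independent,
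\begin{equation}\label{eq:branchlaw}
 \E\,\zeta^{\gamma(u,v)}
 =\sum_{\cH}\zeta^{\gamma_\cH(u,v)}\prod_{B\in\cH,\ B\ne V}\frac1{|\delta(B)|},
\end{equation}
where the sum is over cluster decompositions of $V$.

\subsection{Blossom decompositions}

A \emph{blossom decomposition} of a nonempty set $B$ consists of one of the following structures, together with a blossom decomposition of each child.
\begin{enumerate}[label=(\alph*)]
\item A \emph{star}: a center $c\in B$, a partition of $B\setminus\{c\}$ into $k\ge0$ children, and one edge from $c$ to each child.
\item An \emph{odd cycle}: a partition of $B$ into an odd number $k\ge3$ of children, and $k$ edges joining them in an unoriented cycle.
\end{enumerate}
The sets that occur are \emph{blossoms}, and the selected edges are \emph{tight}. Write $o(\cH)$ for the number of odd cycles in a decomposition $\cH$. Each vertex is the center of exactly one star. Let $T_\cH$ be the set of centers of stars with an even number of children. By induction, every blossom meets $T_\cH$ in an odd number of vertices.

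For a blossom $B$ and $a\in B$, define an edge set $F_B(a)$ as follows. In a star, take all its tight edges, except the one to the child containing $a$ if there is such a child. In an odd cycle, take the alternate edges that pair up the children not containing $a$. Then add $F_{B'}(p)$ for every child $B'$. Here $p=a$ if $a\in B'$, and otherwise $p$ is the endpoint in $B'$ of the edge just taken. Induction shows that $\odd(F_B(a))=(T_\cH\cap B)\sd\{a\}$ and that
\begin{equation}\label{eq:crossings}
 |F_B(a)\cap\delta(B')|=\mathbf 1_{\{a\notin B'\}}
 \quad\text{for every blossom }B'\subsetneq B.
\end{equation}

For a decomposition $\cH$ of $B$, put $\Gamma_\cH(u,v)=F_B(u)\sd F_B(v)$. This path has a recursive description. If $u,v$ lie in the same child, it is the path in that child. Otherwise it passes through the center of a star, or follows the arc of an odd cycle that has an even number of edges. It crosses each child on its way by the recursively defined path.

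\begin{lemma}[Blossom events]\label{lem:cones}
Fix $u\ne v$ and take Laplace weights. There are disjoint events $\Omega_\cH$, indexed by the blossom decompositions of $V$, such that $\Gamma(u,v)=\Gamma_\cH(u,v)$ almost surely on $\Omega_\cH$, and
\begin{equation}\label{eq:coneprob}
 \Prob(\Omega_\cH)=2^{1-|V|+o(\cH)}\prod_{B\in\cH,\ B\ne V}\frac1{|\delta(B)|}.
\end{equation}
\end{lemma}
\begin{proof}
Put $w_e=|J_e|$, $E_-=\{e:J_e<0\}$, and $T=\odd(E_-)\sd\{u\}$. The $w_e$ are independent exponentials. Since $G$ is connected, $T$ is uniform among the odd subsets of $V$, and it is independent of $w$. Let $F(a)$ minimize $w(F)=\sum_{e\in F}w_e$ subject to $\odd(F)=T\sd\{a\}$. The map $F\mapsto F\sd E_-$ turns $J$-weight into $w$-weight up to an additive constant. Hence $\Gamma(u,v)=F(u)\sd F(v)$.

Let $\Omega_\cH$ be the event that $T=T_\cH$ and that there are numbers $y_B>0$, indexed by the blossoms $B\ne V$, with
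\begin{equation}\label{eq:dual}
 w_e\ge\sum_{B:\,e\in\delta(B)}y_B,
 \quad\text{with equality exactly when $e$ is tight.}
\end{equation}
An edge set with odd set $T\sd\{a\}$ meets $\delta(B)$ for each blossom $B\not\ni a$. Its weight is therefore at least $\sum_{B\not\ni a}y_B$. By \eqref{eq:crossings}, $F_V(a)$ attains this bound. Thus $F(a)=F_V(a)$ almost surely on $\Omega_\cH$, which identifies the wall.

The linear map from $(y_B)$ to the weights of the tight edges is block triangular. Each diagonal block relates the children of one blossom to its tight edges. It is an identity matrix for a star. For an odd cycle it is the unsigned incidence matrix, of determinant $\pm2$. The density of the tight weights, multiplied by the probability of the remaining inequalities in \eqref{eq:dual}, is $\exp(-\sum_B|\delta(B)|y_B)$. Integration over $y$ gives \eqref{eq:coneprob}.

To prove disjointness, we recover $\cH$ from $(T,w)$. Put
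\[
 \lambda(B)=\sum_{B\subseteq B'\ne V}y_{B'},\qquad
 h(a)=\sum_{a\in B\ne V}y_B,\qquad
 h(e)=\frac{h(a)+h(b)-w_e}{2}\quad(e=ab),
\]
where the sums run over blossoms. Since $h(a)+w(F(a))$ is constant in $a$, the pair $(T,w)$ determines $h$ up to an additive constant. If $B$ is the smallest blossom containing $a$, then $h(a)=\lambda(B)$. If $B$ is the smallest blossom containing both ends of $e$, then \eqref{eq:dual} says that $h(e)\le\lambda(B)$, with equality exactly when $e$ is tight.

It follows that the components of the graph of vertices and edges with $h\ge t$ are the maximal blossoms with $\lambda(B)\ge t$. Each blossom is such a component at $t=\lambda(B)$, and at no larger $t$. This recovers the blossoms, their levels, and the tight edges.
\end{proof}

We have not yet shown that the events $\Omega_\cH$ have total probability one. That will follow from the comparison below.

\subsection{Two generating functions}

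Work in the commutative algebra $\mathbb R[x_a:a\in V]/(x_a^2:a\in V)$, with basis $x^B=\prod_{a\in B}x_a$. Multiplication in this algebra enforces disjointness of sets. The formula $\partial_ax^B=\mathbf 1_{\{a\in B\}}x^B$ defines commuting derivations. All power series below terminate. Matrices are indexed by $V\times V$, and repeated indices $i,j$ are summed over $V$.

Fix $\kappa>0$ and put $d_B=|\delta(B)|+\kappa|B|$. For $a\ne b$, let $\Delta_{ab}$ be the number of edges joining $a$ and $b$, and let $Z_{ab}$ be the sum of $\zeta_e$ over those edges. Put $\Delta_{aa}=Z_{aa}=-\deg(a)-\kappa$. Then $Z=\Delta$ when $\zeta\equiv1$, and
\begin{equation}\label{eq:laplace}
 \Delta_{ij}\partial_i\partial_jx^B=-d_Bx^B.
\end{equation}
For a decomposition $\cH$ of $B$, put $\pi(\cH)=x^B\prod_{B'\in\cH}d_{B'}^{-1}$. For a blossom decomposition, also put $\pi'(\cH)=2^{o(\cH)-|B|}\pi(\cH)$. Define
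\[
 M_{ab}=\sum_{\text{cluster }\cH}\zeta^{\gamma_\cH(a,b)}\pi(\cH),\qquad
 N_{ab}=\sum_{\text{blossom }\cH}\zeta^{\Gamma_\cH(a,b)}\pi'(\cH),\qquad
 \Psi=\sum_{\text{blossom }\cH}\pi'(\cH).
\]
The first two sums run over decompositions of sets containing $a$ and $b$. The last runs over decompositions of all nonempty sets. Let $Q$ and $P$ be the values of $M$ and $N$ at $\zeta\equiv1$, so that $P_{ab}=\partial_a\partial_b\Psi$. Finally, put
\begin{gather*}
 \Theta=\Delta(1-Q\Delta)^{-1},\qquad
 A=\Delta\bigl(1-(P\Delta)^2\bigr)^{-1},\\
 r_a=\tfrac12x_a\exp(\Delta_{ai}\partial_i\Psi),\qquad
 \cL=A_{ij}\partial_i\partial_j+(\Delta r)_i\partial_i.
\end{gather*}
The matrix $A$ is symmetric.

\begin{lemma}[Recursions]\label{lem:recursions}
We have
\begin{gather}
 \Theta_{ij}\bigl[\partial_i\partial_jM+\partial_iM\,Z(1-MZ)^{-1}\,\partial_jM\bigr]+\diag(x)=0,\label{eq:M}\\
 \Tr\artanh(P\Delta)+\sum_ar_a=0,\label{eq:Psi}\\
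 \cL N+2A_{ij}\,\partial_iN\,ZNZ\bigl(1-(NZ)^2\bigr)^{-1}\partial_jN
 +(1+NZ)\diag(r)(1+ZN)=0.\label{eq:N}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{eq:laplace}, the terms $\Delta_{ij}\partial_i\partial_jM$, $\Tr(P\Delta)$, and $\Delta_{ij}\partial_i\partial_jN$ are minus the corresponding sums with the outermost factor $d_B^{-1}$ removed. We check that the other terms list the possible outermost structures. Diagonal entries of $\Delta$ and $Z$ do not contribute to these terms, because they repeat a variable $x_a$.

The entry $\Theta_{ij}$ lists chains of children joined by edges, from $i$ to $j$. In \eqref{eq:M}, the term $\diag(x)$ lists singletons. The term $(\Theta-\Delta)_{ij}\partial_i\partial_jM$ lists directed cycles in which both ends of the path lie in one child. In the last remaining term they lie in different children. There $Z(1-MZ)^{-1}$ is the arc followed by the path, and $\Theta_{ij}$ is the return arc.

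The element $r_a$ lists stars with center $a$. For odd $k\ge3$, the trace $\Tr(P\Delta)^k/k$ counts each unoriented cycle of $k$ children twice, which supplies its factor $2$. This proves \eqref{eq:Psi}.

The entry $A_{ij}$ lists chains with an odd number of edges. When both ends of the path lie in one child, odd cycles contribute $(A-\Delta)_{ij}\partial_i\partial_jN$, with the two orientations supplying the factor $2$. Stars then contribute $(\Delta r)_i\partial_iN$. The second term of \eqref{eq:N} lists odd cycles with the ends in different children, and the path follows the even arc. The last term lists stars whose center lies on the path.
\end{proof}

\subsection{A change of variables}

Let $S$ be the algebra homomorphism with $Sx_a=2r_a$. Each $Sx^B$ equals $x^B$ plus terms indexed by proper supersets of $B$, so $S$ is invertible. It acts on matrices entry by entry.

\begin{proposition}\label{prop:cayley}
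We have $SM=2(1+NZ)^{-1}N$.
\end{proposition}
\begin{proof}
Put $Y=1+P\Delta$. The definition of $S$ gives the chain rule $\partial_b(Sf)=Y_{bi}S\partial_if$. Differentiating \eqref{eq:Psi} gives $\cL(\partial_a\Psi)=-r_a$. A second application of the chain rule now yields
\begin{align}
 \cL(Sf)&=(Y^{\mathsf T}AY)_{ij}\,S\partial_i\partial_jf
 +\bigl(\cL(\partial_j\Psi)\Delta_{ji}+(\Delta r)_i\bigr)S\partial_if\notag\\
 &=(Y^{\mathsf T}AY)_{ij}\,S\partial_i\partial_jf.\label{eq:intertwine}
\end{align}
Let $\widetilde M=2(1+NZ)^{-1}N$, and let $\widetilde Q$ be its value at $\zeta\equiv1$. Since $1-\widetilde Q\Delta=(1+P\Delta)^{-1}(1-P\Delta)$,
\begin{equation}\label{eq:metric}
 Y^{\mathsf T}AY=\Delta(1+P\Delta)(1-P\Delta)^{-1}=\Delta(1-\widetilde Q\Delta)^{-1}.
\end{equation}

Put $U=(1+NZ)^{-1}$ and $U'=(1+ZN)^{-1}$. Then $U'Z=ZU$, $1-\widetilde MZ=U(1-NZ)$, and $\partial_a\widetilde M=2U(\partial_aN)U'$. Using the symmetry of $A$, we obtain
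\begin{align*}
 \cL\widetilde M&=2U\bigl[\cL N-2A_{ij}\,\partial_iN\,ZU\,\partial_jN\bigr]U',\\
 A_{ij}\,\partial_i\widetilde M\,Z(1-\widetilde MZ)^{-1}\partial_j\widetilde M
 &=2U\bigl[2A_{ij}\,\partial_iN\,ZU(1-NZ)^{-1}\,\partial_jN\bigr]U'.
\end{align*}
Now $U(1-NZ)^{-1}-U=NZ(1-(NZ)^2)^{-1}$. By \eqref{eq:N}, the two right-hand sides add up to $-2\diag(r)=-S\diag(x)$.

Apply $S^{-1}$, and use the chain rule, \eqref{eq:intertwine}, and \eqref{eq:metric}. We find that $S^{-1}\widetilde M$ satisfies \eqref{eq:M}, with $S^{-1}\widetilde Q$ in place of $Q$. For matrices without constant term, the coefficient of $x^B$ in \eqref{eq:M} expresses $d_B[x^B]M$ through coefficients of $M$ and $Q$ indexed by proper subsets of $B$. Since $d_B>0$, induction on $|B|$ gives first $S^{-1}\widetilde Q=Q$ and then $S^{-1}\widetilde M=M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Take the coefficient of $x^V$ in Proposition~\ref{prop:cayley}. It shows that $[x^V](M-2N)$ is a polynomial in $\kappa$, $\zeta$, and the coefficients of $M,N,\Psi$ indexed by proper subsets of $V$. These coefficients stay bounded as $\kappa\downarrow0$, because $G$ is connected. Multiply by $d_V=\kappa|V|$ and let $\kappa\downarrow0$. By \eqref{eq:branchlaw} and \eqref{eq:coneprob},
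\[
 \E\,\zeta^{\gamma(u,v)}=\sum_\cH\Prob(\Omega_\cH)\,\zeta^{\Gamma_\cH(u,v)}.
\]
At $\zeta\equiv1$, this says that the disjoint events $\Omega_\cH$ have total probability one. The right-hand side is therefore $\E\,\zeta^{\Gamma(u,v)}$ for every $\zeta$.
\end{proof}

For example, on a triangle both paths consist of the single edge $uv$ with probability $5/8$. For the wall this is $\Prob(|J_1|<|J_2+J_3|)$, and for the branch it is $\frac12+\frac18$.

\section{Circuits at every scale}\label{sec:circuits}

Let $\Lat_n$ be the square lattice with every edge subdivided into $n$ equal edges, drawn in the plane. For $z\in\Z^2$ and an integer $r$, let $\Lambda_r(z)$ be the set of its vertices within $\ell^\infty$ distance $r$ of $z$. We omit $z$ when it is the origin. All constants in this section are independent of $n$.

A set of vertices \emph{winds around $z$} if it carries a closed path with nonzero winding number around $z$. Let $\cC(z,s)$ be the event that some cluster of the annulus $\Lambda_{10s}(z)\setminus\Lambda_{3s}(z)$ winds around $z$.

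\begin{theorem}[Circuit estimate]\label{thm:circuit}
There are $q>0$ and an integer $s_0\ge2$ such that $\Prob(\cC(z,s))\ge q$ for all $n\ge1$, $z\in\Z^2$, and integers $s\ge s_0$.
\end{theorem}

\subsection{Hitting a symmetry line}

Let $\Phi=\{x,y,x+y,x-y\}$, viewed as a set of linear forms on the plane. Their zero lines cut the plane into eight \emph{octants}, and the reflections in these lines preserve $\Lat_n$. Put
\[
 \Sigma_r(z)=\{a\in\Lat_n\setminus\Lambda_r(z):\varphi(a)=\varphi(z)\text{ for some }\varphi\in\Phi\}.
\]
A lattice path on which $\varphi-\varphi(z)$ changes sign contains a vertex where it vanishes.

\begin{proposition}\label{prop:lines}
There are $p_0>0$ and an integer $K\ge2$ such that, for all integers $n,r\ge1$,
\[
 \Prob\bigl(R_0^{\Lambda_{Kr}}\cap\Sigma_r(0)\ne\varnothing\bigr)\ge p_0.
\]
\end{proposition}

We first show that a long connected set can always be hit from some nearby starting point.

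\begin{lemma}\label{lem:ring}
Let $m\ge1$ be an integer and $o\in m\Z^2$. Let $A$ be a connected set that meets $\Lambda_m(o)$ and is not contained in $\Lambda_{20m}(o)$. There is $z\in m\Z^2$ with $\|z-o\|_\infty=10m$ and
\[
 \Prob\bigl(R_z^{\Lambda_{3m}(z)}\cap A\ne\varnothing\bigr)\ge\tfrac18.
\]
\end{lemma}
\begin{proof}
For each of the eighty candidates $z$, choose any possible value of the range. Let $R_z^*$ be the union of its eight images under the lattice symmetries fixing $z$. Folding a path shows that, in each closed octant at $z$, the set $R_z^*$ contains a path from $z$ to the boundary of $\Lambda_{3m}(z)$.

The sets of two consecutive candidates intersect. To see this, take the candidates to be $(0,0)$ and $(m,0)$. The first set contains a path in the triangle $\{0\le y\le x\le3m\}$ from the origin to the right side. The second contains a path in $\{0\le m-x\le y\}$ from $(m,0)$ to height $3m$. The latter crosses the triangle from its bottom side to its diagonal side, so the paths meet.

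Consequently $\bigcup_zR_z^*$ contains a closed path in $\Lambda_{13m}(o)\setminus\Lambda_{6m}(o)$ that winds once around $o$, and $A$ meets this path. Since the values were chosen arbitrarily, there is a candidate $z$ for which $R_z^*$ meets $A$ for every possible value of the range. The eight images of the range have the same law, which proves the bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lines}]
Suppose that the proposition fails. For each $j$ there are then $n,r$ for which the probability is at most $1/j$ with $K=2j^2$. Put $\rho=jr$ and $D=\Lambda_{j\rho}$. By Lemma~\ref{lem:walk}(i),
\begin{equation}\label{eq:rare}
 \Prob\bigl(R_z^D\cap\Sigma_r(z)\ne\varnothing\bigr)\le1/j
 \qquad(z\in D\cap\Z^2).
\end{equation}
Write $R=R_0^D$ and $T=T^D$, and let $g$ be the last vertex of the walk from $0$. We show that $R$ is nearly contained in two opposite octants, and then obtain a contradiction from a second walk.

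\smallskip
\emph{Step 1: an order on the range.}
Fix $\eta\in(0,1)$ and put $m=\lfloor\eta\rho\rfloor$, so that $m\ge r$ for large $j$. We claim that the following holds with probability tending to one. For every $a\in R$ with $|a|\le\rho/\eta$, there are $z_a\in\Z^2$ and $a'\in R$ such that
\begin{equation}\label{eq:witness}
 \|z_a-a\|_\infty\le11m,\qquad\|a'-a\|_\infty\le14m,\qquad
 T(a')\cap\Sigma_r(z_a)=\varnothing.
\end{equation}
These points $a$ are covered by $O_\eta(1)$ boxes $\Lambda_m(o)$ with $o\in m\Z^2$. Condition on the walk from $0$. If $R$ meets $\Lambda_m(o)$, choose $z$ by Lemma~\ref{lem:ring} with $A=R$. Call $o$ bad if $T(a')$ meets $\Sigma_r(z)$ for every $a'\in R\cap\Lambda_{3m}(z)$.

By Lemma~\ref{lem:walk}, the walk from $z$ in $D$ visits some $a'\in R\cap\Lambda_{3m}(z)$ with conditional probability at least $1/8$, and its range then contains $T(a')$. Summing \eqref{eq:rare} over the eighty candidates gives $\Prob(o\text{ is bad})\le640/j$. This proves the claim.

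Suppose that \eqref{eq:witness} holds for two points $a,b$ with $\|a-b\|_\infty>30m$. Let $U_a,U_b$ be the disjoint squares of radius $15m$ about them. The smaller of $T(a')$ and $T(b')$ avoids both $\Sigma_r(z_a)$ and $\Sigma_r(z_b)$, and it contains a path from $U_a\cup U_b$ to $g$. After exchanging $a$ and $b$ if necessary, the last visit of this path to $U_a\cup U_b$ is a point $b''\in U_b$. From then on the path avoids $\Lambda_r(z_a)\subseteq U_a$, and hence all four lines through $z_a$. Thus
\begin{equation}\label{eq:sameside}
 \bigl(\varphi(b'')-\varphi(z_a)\bigr)\bigl(\varphi(g)-\varphi(z_a)\bigr)>0
 \qquad(\varphi\in\Phi).
\end{equation}

\smallskip
\emph{Step 2: the limiting shape.}
The closed subsets of the plane form a compact metrizable space in the Fell topology. After passing to a subsequence and using a Skorokhod coupling, we may assume that almost surely
\[
 R/\rho\to\cR,\qquad \varphi(g)/\rho\to t_\varphi\in[-\infty,\infty]\quad(\varphi\in\Phi).
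\]
Since $\|g\|_\infty=j\rho$, at most one $t_\varphi$ is finite. Along a further subsequence, almost surely $R$ eventually avoids $\Sigma_r(0)$, and for each rational $\eta$ the conclusion of Step~1 eventually holds. Letting $j\to\infty$ and then $\eta\to0$ in \eqref{eq:sameside}, we can label any two distinct points of $\cR$ as $a,b$ so that, for all $\varphi\in\Phi$,
\begin{equation}\label{eq:order}
 \varphi(b)>\varphi(a)\ \Longrightarrow\ t_\varphi\ge\varphi(a),
 \qquad
 \varphi(b)<\varphi(a)\ \Longrightarrow\ t_\varphi\le\varphi(a).
\end{equation}

We claim that there is a closed octant $O$ such that
\begin{equation}\label{eq:octant}
 \cR\subseteq O\cup(-O),\quad
 \text{and each infinite $t_\varphi$ has the sign of $\varphi$ in the interior of $O$.}
\end{equation}
If all four limits are infinite, their signs determine $O$. Then \eqref{eq:order} gives $b-a\in O$, and \eqref{eq:octant} follows from $0\in\cR$.

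Otherwise, make an orthogonal change of coordinates permuting the four lines, so that $t_y$ is finite and $t_x=t_{x+y}=t_{x-y}=+\infty$. By \eqref{eq:order}, $\cR$ is the graph of a $1$-Lipschitz function $f$ on a closed set $I\ni0$, with $f(0)=0$. The labels $a,b$ are in order of increasing abscissa.

The set $I$ is an interval. Indeed, each point of $R\setminus\Lambda_r$ is joined to $\Lambda_r$ by a path in $R$ that stays in one octant. In the limit, such a path supplies points of $\cR$ of every smaller $\ell^\infty$ norm, on the same side of the vertical axis. On $\cR$ that norm equals $|x|$.

Suppose $f(x_2)>t_y$. Then $f(x_1)\ge f(x_2)$ for all $x_1<x_2$ in $I$. Otherwise continuity would give $x_1<x_2$ with $t_y<f(x_1)<f(x_2)$, contrary to \eqref{eq:order}. Similarly, $f(x_2)<t_y$ implies $f(x_1)\le f(x_2)$ for all $x_1<x_2$. Hence $f-t_y$ does not take both signs, and $f$ is monotone. This proves \eqref{eq:octant}, with $O$ one of the two octants adjacent to the positive horizontal axis.

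\smallskip
\emph{Step 3: a transversal walk.}
At least one of the two lines bounding the octant in \eqref{eq:octant} has infinite $t_\varphi$. There are sixteen pairs consisting of an octant and a bounding line, and the orthogonal maps that permute the four lines act transitively on these pairs. We may therefore fix orthonormal coordinates in which, with probability at least $1/16$, \eqref{eq:octant} holds for
\[
 O_2=\{0\le y\le-x\},\qquad\text{and}\quad t_{x+y}=-\infty.
\]
These coordinates may exchange the lattice axes and diagonals. They do not change the set of four lines or the group of lattice symmetries. Boxes keep their original meaning.

Below, ``near'' means within distance $o(\rho)$, for a suitable deterministic rate. With probability at least $1/16-o(1)$, the walk from $0$ has these properties:
\begin{enumerate}[label=(\alph*)]
\item the part of $R$ within distance $30\rho$ of $0$ is near $O_2\cup(-O_2)$;
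\item $R$ contains a path near $O_2$, from near $0$ to distance $10\rho$;
\item $(x+y)(g)<-4\rho$.
\end{enumerate}
For (b), follow a path in $R$ from $\Lambda_r$ to $g$ inside the octant of $g$. That octant shares at least three signs with $O_2$, so it equals $O_2$ or is adjacent to it. Its points near $-O_2$ are therefore near $0$, and (a) applies.

Put $O_1=\{0\le x\le y\}$. The range of the walk from $0$ in $\Lambda_{10\rho}$ is contained in $R$, so with probability $1-o(1)$ it is near a pair of opposite octants. By lattice symmetry, with probability at least $1/8-o(1)$ it is near $O_1\cup(-O_1)$ and its last vertex is near $O_1$. It then contains a path near $O_1$, from near $0$ to distance $10\rho$.

Choose $z\in\Z^2$ within distance one of the point with coordinates $(-2\rho,-\rho)$. Measure positions from $z$, in units of $\rho$. The two double cones intersect in
\[
 \bigl(O_1\cup(-O_1)\bigr)\cap\bigl((2,1)+(O_2\cup(-O_2))\bigr)
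 =\{0\le x\le y,\ y\ge1,\ x+y\le3\}.
\]
This is a quadrilateral on which $x+y\ge1$. A path near $O_1$ as above crosses a slight enlargement of it from the side $y=1$ to the side $x+y=3$. The path in (b) crosses it from the side $x=y$ to the side $x=0$. The two paths must meet.

Condition on a walk from $0$ satisfying (a)--(c). By Lemma~\ref{lem:walk}(iii), with conditional probability at least $1/8-o(1)$ the walk from $z$ first meets $R$ at a vertex $a$ near the quadrilateral. In particular $(x+y)(a-z)>0$, whereas $(x+y)(g-z)<0$ by (c). The connected set $T(a)\subseteq R\cap R_z^D$ contains both $a$ and $g$. It avoids $\Lambda_r(z)$ by (a), since $(-2,-1)\notin O_2\cup(-O_2)$. It therefore meets $\Sigma_r(z)$. Thus the probability in \eqref{eq:rare} is at least $1/128-o(1)$, a contradiction.
\end{proof}

\subsection{A Harnack inequality}

\begin{lemma}\label{lem:harnack}
For all $n,r\ge1$, one of the sets $\{(\pm r,0),(0,\pm r)\}$ and $\{(\pm r,\pm r)\}$ has the following property. For every $v$ in the set, every $z\in\Z^2$, every finite $D\supseteq\Lambda_{Kr}(z)$, and every set $E_0$ of edges leaving $D$,
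\begin{equation}\label{eq:harnack}
 \Prob(X_z^D\in E_0)\ge\frac{p_0}{16}\,\Prob(X_{z+v}^D\in E_0).
\end{equation}
The same holds in any graph that agrees with $\Lat_n$ on $\Lambda_{Kr}(z)$ and its incident edges.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:lines}, the walk from $z$ in $\Lambda_{Kr}(z)$ hits one of the eight rays of $\Sigma_r(z)$ with probability at least $p_0/8$. The same is true for the rotations of that ray by right angles. Choose the set of vectors pointing along these four rays, and fix $v$ in it.

Let $\alpha$ be a path from $z+v$, stopped when it first leaves the box. Suppose that the range contains a path from $z$ to the ray beyond $z+v$. Fold both paths into one closed half-plane bounded by $z+\mathbb Rv$. The folded path from $z$ lies in the box, and it contains $z+v$ or separates it from infinity in that half-plane. So the folded paths meet. Hence $\alpha$ meets the range or its mirror image, and by symmetry it meets the range with probability at least $p_0/16$.

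Now condition on the walk from $z+v$ in $D$. Its range and exit edge contain such a path $\alpha$. Parts (iii) and (ii) of Lemma~\ref{lem:walk} show that $X_z^D=X_{z+v}^D$ with conditional probability at least $p_0/16$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
Take $z=0$, $s\ge s_0=20K$, and $r=\lfloor s/(20K)\rfloor$. Consider the polygonal line with successive vertices
\[
 (-8s,-5s),\quad(5s,-5s),\quad(5s,5s),\quad(-5s,5s),\quad(-5s,-8s).
\]
It goes around the origin and crosses itself at $(-5s,-5s)$. Lift the graph $\Lat_n\setminus\Lambda_{2s}$ and this line to the universal cover of the punctured plane. Let $\widetilde D$ be the corridor of $\ell^\infty$ radius $s$ around the lifted line. It projects into $\Lambda_{10s}\setminus\Lambda_{3s}$, and its first and last legs lie on different sheets. Let $E_0$ be the set of edges leaving its far end, at height $-9s$.

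Start a walk on the last leg at $(-5s,-9s+\lfloor s/2\rfloor)$. With probability $1/4$ it leaves the box of radius $\lfloor s/2\rfloor$ through the bottom side, and hence leaves $\widetilde D$ through $E_0$. Apply \eqref{eq:harnack} repeatedly, moving the starting point backwards along the corridor within distance $2r$ of its center line. After $O(K)$ steps we reach a point $z_*$ within $2r$ of the start of the line. Thus
\[
 \Prob\bigl(X_{z_*}^{\widetilde D}\in E_0\bigr)\ge q
\]
for an absolute constant $q>0$. On this event the range crosses the square $\Lambda_s((-5s,-5s))$ horizontally on one sheet and vertically on another. It therefore contains two distinct vertices with the same projection.

Couple this walk with the walk in $\Lambda_{10s}\setminus\Lambda_{3s}$ from the projection of $z_*$. A planar block that does not wind around $0$ lifts isomorphically, and its outgoing edges correspond bijectively to those of its lift. Until a winding block appears, we can therefore use corresponding arrows in the two walks. A planar step to a new vertex lifts to a step to a new vertex. A planar step into an earlier block lifts either to a step into the corresponding block, or to a step into another lift of that block. In the first case both walks perform the same merger. In the second, the merged planar block winds around $0$.

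If no winding block appears before the lifted walk stops, the projection is thus injective on the lifted range. Hence a winding block appears with probability at least $q$. It is a cluster of the annulus.
\end{proof}

\begin{corollary}[Obstacles]\label{cor:obstacle}
Let a finite connected plane graph agree with $\Lat_n$ on the annulus $\Lambda_{10s}(z)\setminus\Lambda_{3s}(z)$ and its incident edges, where $s\ge s_0$. On $\cC(z,s)$, a branch with both ends outside $\Lambda_{10s}(z)$ avoids $\Lambda_{3s}(z)$, and a branch with both ends in $\Lambda_{3s}(z)$ stays in $\Lambda_{10s}(z)$. These events have probability at least $q$ and are independent for disjoint annuli.
\end{corollary}
\begin{proof}
The event depends only on arrows of subsets of the annulus. A winding cluster of the annulus is a cluster of the whole graph, and it separates the inside of the annulus from the outside. A branch violating either assertion would visit this cluster, leave it, and visit it again. Lemma~\ref{lem:single} excludes this.
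\end{proof}

\section{Dimension bounds}\label{sec:dimension}

Subdivide every edge of the dual graph into $n$ edges with independent Laplace weights. An edge set whose odd vertices are original vertices uses all or none of the pieces of each edge. The wall in the subdivided graph is thus the wall in the original graph with weights that are sums of $n$ Laplace variables.

The wall is unchanged when all weights are divided by $\sqrt{2n}$, and it is locally constant outside finitely many hyperplanes. By the central limit theorem, its law on a fixed graph converges to the law of the Gaussian wall as $n\to\infty$. By Theorem~\ref{thm:exact}, it suffices to prove our estimates for the branch $\gamma(u,v)$ of the subdivided dual graph, uniformly in $n$. We place the dual vertices at integer points.

\subsection{Upper bounds}

The annuli of the events $\cC(z,4^i\ell)$, $i\ge0$, are disjoint. Corollary~\ref{cor:obstacle} therefore gives $\beta\in(0,1)$ such that, for integers $\ell\ge s_0$,
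\begin{equation}\label{eq:many}
 \Prob\bigl(\text{none of the events }\cC(z,4^i\ell)\text{ with }4^i\ell\le h/100\text{ occurs}\bigr)\le C(\ell/h)^\beta,
\end{equation}
provided these annuli lie in the lattice part of the graph.

\begin{proof}[Proof of \eqref{eq:upper}]
Cover the cylinder by a regular array of $O((L/s)^2)$ discs of radius $s$. Each lies in a box of radius $3\ell$, where $\ell=\lceil s\rceil+s_0$. By \eqref{eq:many} and Corollary~\ref{cor:obstacle}, the branch meets a disc at distance $h\ge s$ from the two ends of the cylinder with probability at most $C(s/h)^\beta$. Summing over the rows of the array gives
\[
 \E\,\cN_s(\Gamma_L)\le C\frac Ls\sum_{1\le i\le CL/s}i^{-\beta}\le C(L/s)^{2-\beta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:droplet}]
For fixed boundary spins, absorb their signs into the couplings and identify the boundary to one vertex. This preserves planarity and the law of the couplings. Let $a,b$ be the ends of the edge dual to $e$, and delete that edge from the dual graph. The two constrained minimizers correspond to $F_\varnothing$ and $F_{\{a,b\}}$ in the remaining graph. The boundary of $\mathcal D(e)$ is therefore $\Gamma(a,b)$ together with the deleted edge.

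Apply \eqref{eq:many} with $z=a$, $\ell=s_0$, and $h=r$. Except with probability $Cr^{-\beta}$, Corollary~\ref{cor:obstacle} confines this boundary to the square of radius $r/10$ about $a$. The droplet then lies in the same square. This proves the tail bound. If $e$ is at distance $h\ge1$ from the boundary, it follows that $\E|\mathcal D(e)|\le Ch^{2-\beta}+CL^2h^{-\beta}$. Averaging over $e$ proves the second assertion.
\end{proof}

\subsection{A gain in length at each scale}

Lift the cylinder and its events $\cC(z,s)$ periodically to the plane. Let $\gamma$ be the lifted part of the branch from its first visit to height $\lfloor L/2\rfloor$ until it first reaches distance $L/8$ from that point. Choose the lift that starts in a fixed fundamental strip.

A \emph{$t$-chain} is a sequence of vertices of $\gamma$, in any order, that begins at its first vertex, ends at its last vertex, and has steps of length at most $t$. Let $\nu(t)$ be the least number of steps in a $t$-chain. Then $\nu(t)\ge L/(8t)$.

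\begin{lemma}\label{lem:gain}
There are an integer $k\ge100$ and $c_1>0$ with the following property. If $\ell\ge s_0$ is an integer and $t=k\ell\le c_1L$, then
\[
 \Prob\bigl(\nu(t/k^2)<(k^2+\tfrac14)\,\nu(t)\bigr)\le Ce^{-cL/t}.
\]
\end{lemma}
\begin{proof}
Tile the plane by squares of side $t$, and consider those that meet the heights between $L/4$ and $3L/4$. Call a square \emph{good} if the following holds. For all $a,b\in\ell\Z^2$ within distance $3t$ of the square, with $|a-b|\ge t/2$, the event $\cC(z,\ell)$ occurs for some $z\in\Z^2$ within distance one of the segment $[a,b]$.

There are at most $Ck^4$ such pairs, and each segment admits at least $k/100$ disjoint annuli. Hence a square is bad with probability at most
\[
 \theta_k=Ck^4(1-q)^{k/100},
\]
which tends to zero as $k\to\infty$. Goodness depends only on arrows of sets within distance $4t$ of the square.

We claim that $k^2+1$ consecutive steps of a $(t/k^2)$-chain, starting in a good square, have total displacement at most $t$. Suppose not. The polygon formed by these steps has length at most $(1+k^{-2})t$, and its ends are more than $t$ apart. It therefore lies within distance
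\[
 \tfrac t2\sqrt{(1+k^{-2})^2-1}\le t/k=\ell
\]
of the line through its ends. Every point of the segment between the ends is consequently within $\ell$ of the polygon. Round the ends to $\ell\Z^2$ and use goodness. We obtain $z$ such that $\cC(z,\ell)$ occurs and some vertex of the chain is within distance
\[
 1+\ell/\sqrt2+\ell+\ell/k<3\ell
\]
of $z$. This contradicts Corollary~\ref{cor:obstacle} and proves the claim.

Call a $t$-chain $p_0,\ldots,p_m$ \emph{reduced} if nonconsecutive points are more than $t$ apart. Record the squares containing $p_0,\ldots,p_{m-1}$. At most $C(L/t)^225^m$ sequences of squares can arise in this way. In any such sequence, each term is within distance $10t$ of at most $C_1$ terms, where $C_1$ is absolute.

If more than half of the terms are bad, we can thus select at least $m/(2C_1)$ bad terms at mutual distance greater than $10t$. Their dependence regions are disjoint on the cylinder as well, because $\gamma$ has diameter at most $L/4+2$. The probability that this happens for some reduced chain is at most
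\[
 \sum_{m\ge L/(8t)}C(L/t)^2\,50^m\,\theta_k^{m/(2C_1)}\le Ce^{-cL/t},
\]
once $k$ is fixed sufficiently large. Work outside this event.

Take a $(t/k^2)$-chain with $\nu(t/k^2)$ steps and cut it successively into groups. A group has $k^2+1$ steps if it starts in a good square, and $k^2$ steps otherwise. The last group may be shorter. By the claim, the endpoints of the groups form a $t$-chain.

A shortest subsequence of these endpoints that is still a $t$-chain is reduced. Let $m\ge\nu(t)$ be its number of steps. Its first $m$ points start distinct groups, and at least half of them lie in good squares. Therefore
\[
 \nu(t/k^2)\ge k^2m+\tfrac12m-(k^2+1)\ge(k^2+\tfrac14)m,
\]
provided $m\ge4(k^2+1)$. This holds if $c_1$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:length} and~\ref{thm:cover}]
It suffices to prove \eqref{eq:lower} when $L/s$ is large. Put $t_0=\lceil2s\rceil+s_0$ and $t_i=k^{2i}t_0$. Let $I$ be the largest index with $t_I\le\sqrt{Lt_0}$. Apply Lemma~\ref{lem:gain} at the scales $t_1,\ldots,t_I$. The total failure probability is at most $Ce^{-c\sqrt{L/s}}$. On the complementary event,
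\[
 \nu(t_0)\ge(k^2+\tfrac14)^I\frac L{8t_I}
 =\Bigl(1+\frac1{4k^2}\Bigr)^I\frac L{8t_0}
 \ge c(L/s)^{1+\varepsilon_1},
 \qquad \varepsilon_1=\frac{\ln(1+1/(4k^2))}{4\ln k}.
\]

Enlarge the discs in an optimal cover of $\Gamma_L$ by $1/2$, so that they cover the vertices of $\gamma$. From the current vertex, choose a disc containing it, and jump to the vertex following the last visit of $\gamma$ to that disc. If there is no such vertex, jump to the end. Each disc is used at most once, and each jump has length at most $2s+2\le t_0$. Hence $\nu(t_0)\le\cN_s(\Gamma_L)$. This proves \eqref{eq:lower}, and both \eqref{eq:lower} and \eqref{eq:upper} hold with $\varepsilon=\min\{\varepsilon_1,\beta\}$.

Two sets $A,A'$ at Hausdorff distance at most $\tau$ satisfy $\cN_{2\tau}(A)\le\cN_\tau(A')$. Both estimates therefore pass to any subsequential limit of $L^{-1}\Gamma_L$, with $L/s$ replaced by $1/\tau$ and with different constants. Markov's inequality and the Borel--Cantelli lemma along $\tau=2^{-i}$ give the bounds on the box dimensions. This completes the proof of Theorem~\ref{thm:cover}.

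Finally, $\cN_1(\Gamma_L)\le|\Gamma_L|\le C\cN_1(\Gamma_L)$. Theorem~\ref{thm:length} follows from the case $s=1$ and Markov's inequality, after halving $\varepsilon$.
\end{proof}

\section{Limitations and open problems}\label{sec:scope}

The exponent $\varepsilon$ is not explicit, because Proposition~\ref{prop:lines} is proved by compactness. We do not show that $\ln|\Gamma_L|/\ln L$ converges, or that the scaling limit is unique. Simulations have compared the wall with a Schramm--Loewner evolution \cite{AHHM,BLM}. For Laplace couplings, Theorem~\ref{thm:exact} makes these questions equivalent to the same questions about branches of the minimal spanning arborescence.

The coupling law enters through Lemma~\ref{lem:cones}, and the argument does not cover general distributions such as $\pm1$ couplings. Theorem~\ref{thm:exact} holds on every graph, but its interpretation in terms of spins requires planar duality. It gives no information in three dimensions or at positive temperature. It also describes only one wall at a time. The question in \cite{BG} of whether the Fourier spectral sample has dimension greater than one involves simultaneous changes of many couplings, and it remains open.

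\end{document}
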